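\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\F{\mathbb F}
\def\<{\langle}
\def\>{\rangle}
\def\Sym{\operatorname{Sym}}

\title{The identity problem for finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm can decide whether one group law implies another in all finite groups. The problem stays undecidable when either of the two laws is suitably fixed, when attention is confined to finite $p$-groups for any given prime $p$, and when the implication is known to fail for infinite groups. The proof rests on the construction of a single word whose word maps reproduce every conjugation-invariant $n$-ary relation on every group in a given proper variety.
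\end{abstract}

\maketitle

\section{Introduction}

Groups can be specified by relations, which are imposed on particular elements, or by laws, which are imposed on all elements. In each case one can ask for an algorithm that recognises consequences, and one can ask this for all groups or only for finite ones.

For relations both questions have negative answers. The first is the word problem. The second was settled by Slobodskoi \cite{Slo}, following Gurevich's work on semigroups \cite{Gur}, and Kharlampovich \cite{Kha} treated finite nilpotent groups. Bridson and Wilton \cite{BW} went on to show that even the existence of a non-trivial finite quotient is undecidable. Their conjecture that this persists for hyperbolic groups now follows from \cite[\S9]{BW} and the discovery of hyperbolic groups that are not residually finite \cite{OAI,ST,LM}.

For laws, Murskii \cite{Mur} proved undecidability for semigroups, Kleiman \cite{Kl79,Kl82} for groups, and Albert, Baldinger and Rhodes \cite{ABR} for finite semigroups; the survey \cite{KS} describes the background. This leaves the \emph{identity problem for finite groups}: given words $u$ and $v$, does every finite group that satisfies the law $u$ also satisfy $v$? We know of no earlier solution, and the purpose of this paper is to provide one.

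\begin{thmA}\label{t:main}
There is a word $u$ for which no algorithm can decide whether a given word is a law in every finite group satisfying $u$.
\end{thmA}

More precisely, there is a recursive sequence of words $v_k$, in a fixed finite set of variables, such that
\[
\{k\in\N\mid \text{some finite group satisfies $u$ but not $v_k$}\}
\]
is recursively enumerable and not recursive. In particular, the order of the smallest such group has no recursive bound. The law $u$ cannot bound the exponent, for the solution of the restricted Burnside problem would then leave only finitely many groups to examine.

Theorem \ref{t:tri} sharpens this in two ways. Given any prime $p$, one can choose $u$ so that the conclusion of Theorem \ref{t:main} holds for \emph{every} class of groups that contains the finite $p$-groups. This covers finite soluble groups and nilpotent groups, and for the class of all groups it recovers Kleiman's undecidability theorem. Secondly, the difficulty is not inherited from infinite groups: the problem for finite groups remains undecidable on a recursive set of words, none of which is a consequence of $u$.

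One can also fix the conclusion and vary the hypothesis, as in the triviality problem of \cite{BW}.

\begin{thmA}\label{t:fixed}
There is a word $v$ for which no algorithm can decide, given a word $u$, whether every finite group satisfying $u$ satisfies $v$. Consequently it is undecidable whether two laws define the same class of finite groups. For each prime $p$, the same statements hold for finite $p$-groups.
\end{thmA}

The obstacle to deducing such results from Slobodskoi's theorem is that a law must survive every substitution, whereas the relations that simulate a machine make sense at just one tuple of elements. Our main technical result removes this obstacle. It provides a word that is switched on at a prescribed set of tuples and switched off at all others.

\begin{thmA}[Universal Word Theorem]\label{t:tech}
Given a prime $p$, a non-trivial reduced word $\lambda$ and an integer $n\ge1$, one can compute a word $\Phi(x_1,\dots,x_n;y_1,\dots,y_m)$ with the following property.

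Let $Q$ be a group satisfying the law $\lambda$, and let $X\subseteq Q^n$ be a non-empty set that is invariant under simultaneous conjugation. Then there are a group $E$, an epimorphism $E\to Q$, written $x\mapsto\bar x$, and a function $\Psi:E^m\to E$, not identically $1$, such that for all $\mathbf x\in E^n$ and $\mathbf y\in E^m$
\[
\Phi(\mathbf x;\mathbf y)=
\begin{cases}\Psi(\mathbf y)&\text{if }\bar{\mathbf x}\in X,\\ 1&\text{otherwise.}\end{cases}
\]
The kernel of $E\to Q$ is a soluble $p$-group, and it is finite if $Q$ is finite.
\end{thmA}

The point is that $\Phi$ depends on neither $Q$ nor $X$. It yields an exact translation of relations into laws.

\begin{thmA}\label{t:rel}
Fix a prime $p$ and a non-trivial reduced word $\lambda$. There is an algorithm that assigns a word $u$ to each finite presentation of a group $G$, and a word $v_w$ to each word $w$ in its generators, with the following property. If $\mathcal C$ is the class of all groups, of finite groups, of finite soluble groups or of finite $p$-groups, then the following are equivalent:
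\begin{enumerate}
\item $w$ is killed by every homomorphism from $G$ to a group in $\mathcal C$ that satisfies $\lambda$;
\item every group in $\mathcal C$ that satisfies $u$ also satisfies $v_w$.
\end{enumerate}
\end{thmA}

The closest antecedent of Theorem \ref{t:tech} is the method of Vaughan-Lee \cite{VL}, Bryant \cite{Bry} and Kleiman \cite{Kl82} for producing independent laws. It exploits the fact that, in suitable groups, $[a,a^g]$ is additive in $a$ when $g$ is an involution. Lemma \ref{l:frob} is a version of that device for an arbitrary prime; related uses of the Frobenius map occur in the theory of polynomial identities \cite{Shc}. What we add is a rigid way of storing an entire tuple in the element $g$, and a simulation of machines that survives in finite quotients.

We should be clear about the limits of these results. They are a companion to the theorems of \cite{BW} and do not subsume them. They also leave untouched the harder geometric questions in this area, such as whether residual finiteness is decidable for hyperbolic groups.

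Section \ref{s:machine} describes the machine that we shall simulate. Section \ref{s:strategy} outlines the proof of Theorem \ref{t:tech}. Its two main steps occupy Sections \ref{s:record} and \ref{s:read}, and it is completed in Section \ref{s:proof}. Theorems \ref{t:main} and \ref{t:fixed} are proved in Section \ref{s:laws}, and Theorem \ref{t:rel} in Section \ref{s:rel}.

\subsection*{Conventions}
The prime $p$ is fixed throughout. Groups act on the right, $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. Longer commutators are left-normed. Finitely many laws are equivalent to one, namely their product written in disjoint sets of variables, and we make this replacement without comment.

\section{A reversible machine}\label{s:machine}

In this section we express computation in terms of affine maps, in such a way that a terminating computation can be seen modulo a power of $p$. Two familiar ideas are used: a history register makes the machine reversible \cite{Ben}, and a clock exposes infinite computations in periodic groups (cf.\ \cite{Slo}).

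Fix a deterministic Turing machine with states $1,\dots,s$ and initial state $1$. It has two halting states, one accepting and one rejecting, and it takes a unary input $k\in\N$. By running different programs on even and odd inputs, we arrange that:
\begin{itemize}
\item[(M1)] no recursive set contains every accepted input and no rejected input;
\item[(M2)] no odd input is accepted, and the set of rejected odd inputs is not recursive.
\end{itemize}
We may take the tape symbols to be $0,\dots,D-1$, where $0$ is the blank and $D$ is a power of $p$. Each half of the tape is then a natural number in base $D$, with its least significant digit next to the head. The scanned square belongs to the right half.

A \emph{move} is a triple $(i,c,d)$ consisting of a non-halting state, the symbol to the left of the head, and the scanned symbol. Number the moves $\nu=1,2,\dots$, and let $L$ be a power of $p$ that exceeds all of these numbers. Suppose that in move $\nu=(i,c,d)$ the machine writes $d'$ and enters state $j$. For $\mathbf z=(z_1,\dots,z_4)$ define
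\begin{align*}
\sigma_\nu(\mathbf z)&=(i,\ Dz_1+c,\ Dz_2+d,\ z_3,\ z_4),\\
\tau_\nu(\mathbf z)&=
\begin{cases}
(j,\ D^2z_1+Dc+d',\ z_2,\ Lz_3+\nu,\ z_4+1)&\text{(head moves right)},\\
(j,\ z_1,\ D^2z_2+Dd'+c,\ Lz_3+\nu,\ z_4+1)&\text{(head moves left)}.
\end{cases}
\end{align*}
The last two coordinates are the history and the clock. The \emph{run} on input $k$ starts at
\[
\mathbf c_k=(1,\ 0,\ 1+D+\dots+D^{k-1},\ 0,\ 1)\in\Z^5
\]
and proceeds by steps $\sigma_\nu(\mathbf z)\mapsto\tau_\nu(\mathbf z)$.

Let $Q$ be $\Z$, or $\Z/q$ with $q>s$. A subset $Y\subseteq\{1,\dots,s\}\times Q^4\subseteq Q^5$ is \emph{admissible} if none of its points has accepting state or clock $0$, and
\[
\sigma_\nu(\mathbf z)\in Y\iff\tau_\nu(\mathbf z)\in Y\qquad\text{for all $\nu$ and all }\mathbf z\in Q^4 .
\]

\begin{proposition}\label{p:machine}
If $k$ is not accepted, then $\mathbf c_k$ lies in an admissible subset of $\Z^5$. If $k$ is rejected, then for some power $q>s$ of $p$ the image of $\mathbf c_k$ lies in an admissible subset of $(\Z/q)^5$.
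\end{proposition}

\begin{proof}
Work over $\Z$ or over the $p$-adic integers $\Z_p$. Each $\sigma_\nu$ and each $\tau_\nu$ is injective. The images of the $\sigma_\nu$ are pairwise disjoint. So are the images of the $\tau_\nu$, because the history is congruent to $\nu$ modulo $L$. Hence the rules $\sigma_\nu(\mathbf z)\mapsto\tau_\nu(\mathbf z)$ define a partial injection $f$. Its domain contains no point with halting state, and its image contains no point whose history is divisible by $L$.

It follows that if $O$ is any set of points with history divisible by $L$, then the union of the forward orbits of the points of $O$ is closed under both $f$ and $f^{-1}$. Taking $O=\{\mathbf c_k\}$ over $\Z$ proves the first assertion.

Suppose that $k$ is rejected after $t$ steps. Over $\Z_p$, the map $f$ is a homeomorphism between compact open subsets of $\{1,\dots,s\}\times\Z_p^4$. Choose a compact open neighbourhood $O$ of $\mathbf c_k$ so small that its histories are divisible by $L$, that $f^t$ is defined on $O$ and takes it into the rejecting state, and that the clock does not vanish on
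\[
Y=O\cup f(O)\cup\dots\cup f^t(O).
\]
The set $Y$ is closed under $f^{\pm1}$ and contains no point with accepting state. It is compact and open, so it is the full preimage of its reduction modulo some power $q>s$ of $p$. This reduction is admissible.
\end{proof}

\section{A strategy for proving Theorem \ref{t:tech}}\label{s:strategy}

Fix $\lambda$ and $n$. Choose $c$ so that $\lambda$ is non-trivial in the free nilpotent group of class $c$ on its variables, and put
\[
\kappa=2n+2,\qquad l=\max(\kappa,c),\qquad e=p^{\kappa+2}.
\]
The universal word will be
\begin{equation}\label{e:Phi}
\Phi=[\,\omega,\ \alpha,\ \alpha^{\gamma},\ \alpha^{\gamma^2},\ \dots,\ \alpha^{\gamma^{p-1}}\,],
\end{equation}
where $\gamma$, $\alpha$ and $\omega$ are words in disjoint sets of variables, and only $\gamma$ involves $x_1,\dots,x_n$.

\subsection*{Step 1: recording the tuple}
We construct an extension $P$ of $Q$ in which $\gamma$ takes its values in an elementary abelian normal subgroup $A$. For suitable values of the auxiliary variables, the value of $\gamma$ determines $\bar{\mathbf x}$. Moreover, unsuitable values cannot imitate suitable ones. Thus $X$ is encoded by a subset $S\subseteq A$.

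\subsection*{Step 2: reading the record}
The set $S$ has no useful algebraic structure. Nevertheless, there is a commutative algebra $R$ with a $P$-action in which, for suitable $v$ and all $g\in A$, the product of $v,vg,\dots,vg^{p-1}$ is non-zero exactly when $g\in S$.

\subsection*{Step 3: returning to words}
Products in $R$ are computed by commutators in a semidirect product of $R$ with a group of units. The words $\omega$ and $\alpha$ serve to force the entries of (\ref{e:Phi}) into the correct subgroups.

\medskip
Two finite groups, independent of $Q$, will ensure that our words take non-trivial values.

\begin{lemma}\label{l:aux}
\begin{enumerate}
\item There is a finite $p$-group $T$ satisfying $\lambda$ such that $\lambda$ takes a non-zero value $b\in\F_p[T]$ in the group $\F_p[T]\rtimes T$.
\item One can compute a finite $p$-group $U$ of class at most $c$, of exponent $f$ say, such that the word
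\[
\omega=[y^f,\lambda^e]
\]
takes a non-zero value in $\F_p[U]$ in the group $\F_p[U]\rtimes U$. Here $y$ is a variable that does not occur in $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T_0=1$ and $T_{j+1}=\F_p[T_j]\rtimes T_j$. By the Kaloujnine--Krasner embedding theorem and induction on the order, every finite $p$-group embeds in some $T_j$. Since free groups are residually finite $p$-groups, $\lambda$ fails in some $T_j$. Let $T$ be the term preceding the first failure.

(2) Finitely generated free nilpotent groups are torsion-free and residually finite $p$-groups. So a search will find a finite $p$-group $U_0$ of class at most $c$ in which $\lambda^e$ takes a value $t'\ne1$. Let $f$ be the exponent of $U_0$, and let $U=U_0\times\<t\>$ with $t$ of order $f$. If $y$ is the product of $t$ and the basis vector $1\in\F_p[U]$, then $y^f=1+t+\dots+t^{f-1}\in\F_p[U]$. Hence $\omega$ takes the value $(1+t+\dots+t^{f-1})(t'-1)\neq0$.
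\end{proof}

\section{Recording a tuple in a commutator}\label{s:record}

We begin with a uniqueness statement for Lie monomials. In the next lemma, brackets are the commutators $ab-ba$ of the tensor algebra, and $\<\cdot\>$ denotes linear span.

\begin{lemma}\label{l:lie}
Let $M=M_0\oplus\dots\oplus M_n$ be a vector space over $\F_p$. Let $w_1,w_2\in M_0$ be linearly independent, and let $w_{2i+1},w_{2i+2}\in M_i$ be non-zero for $1\le i\le n$. Then $[w_1,\dots,w_\kappa]\ne0$. If $v_1,\dots,v_\kappa\in M$ and
\[
[v_1,\dots,v_\kappa]=[w_1,\dots,w_\kappa],
\]
then $\<v_1,v_2\>=\<w_1,w_2\>$ and $\<v_j\>=\<w_j\>$ for all $j\ge3$.
\end{lemma}

\begin{proof}
We first claim that, in any vector space, $[v_1,\dots,v_d]\ne0$ if and only if $v_1,v_2$ are independent and $v_3,\dots,v_d$ are non-zero. By induction, it is enough to show that a non-zero Lie monomial $\Lambda$ of degree $d\ge2$ does not commute with a non-zero vector $v$. Expand $\Lambda$ in a basis containing $v$. Since $\Lambda$ vanishes in the symmetric algebra, the monomial $v^d$ does not occur in it. Choose a monomial $\mu$ of $\Lambda$ whose initial string of $v$'s is as short as possible. Then $\mu v$ occurs in $\Lambda v$ and not in $v\Lambda$. This proves the claim, and with it the first assertion.

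Now let $\Lambda$ be the common value of the two brackets, and let $\mathcal L$ be the set of lines $\ell\subseteq M$ such that $\Lambda$ vanishes in the tensor algebra of $M/\ell$. By the claim, $\mathcal L$ consists of the lines in the plane $\<w_1,w_2\>$ and the lines $\<w_j\>$ with $j\ge3$. It has the same description in terms of the $v_j$.

In particular, each line of the plane $\<v_1,v_2\>$ lies in one of the summands $M_i$, so the whole plane lies in a single summand. A plane contains at least three lines, whereas for $i\ge1$ at most two members of $\mathcal L$ lie in $M_i$. Hence $\<v_1,v_2\>=\<w_1,w_2\>$.

Each $v_j$ also lies in a summand. Grade the tensor algebra by giving $M_0$ degree $1$ and $M'=M_1\oplus\dots\oplus M_n$ degree $0$. Since $\Lambda$ has degree $2$, we have $v_j\in M'$ for all $j\ge3$. The component of $\Lambda$ in $M_0^{\otimes2}\otimes (M')^{\otimes(\kappa-2)}$ is therefore
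\[
[v_1,v_2]\otimes v_3\otimes\dots\otimes v_\kappa=[w_1,w_2]\otimes w_3\otimes\dots\otimes w_\kappa .
\]
A non-zero pure tensor determines its factors up to scalars.
\end{proof}

Let $\lambda',\lambda'',\lambda_1,\dots,\lambda_n$ and $\mu_0,\dots,\mu_l$ be copies of $\lambda$ in disjoint sets of variables, and define
\[
\gamma=[\lambda',\lambda'',\lambda_1,\lambda_1^{x_1},\dots,\lambda_n,\lambda_n^{x_n}],
\qquad
\alpha=[\mu_0,\mu_1,\dots,\mu_l].
\]
We write $\gamma=\gamma(\mathbf x;\mathbf y')$, where $\mathbf y'$ lists the variables other than the $x_i$.

\begin{proposition}\label{p:record}
Let $Q$ and $X$ be as in Theorem \ref{t:tech}. There are an epimorphism $P\to Q$, an elementary abelian normal $p$-subgroup $A\le P$, a subset $S\subseteq A\smallsetminus\{1\}$, and a non-empty set $\mathcal G$ of values of $\mathbf y'$ in $P$, with the following properties.
\begin{enumerate}
\item The kernel of $P\to Q$ is a soluble $p$-group, finite if $Q$ is finite.
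\item $S$ is closed under conjugation in $P$ and under taking powers prime to $p$.
\item Every value of $\gamma$ in $P$ lies in $A$, and $\gamma(\mathbf x;\mathbf y')\in S$ if and only if $\bar{\mathbf x}\in X$ and $\mathbf y'\in\mathcal G$.
\item The words $\lambda^{p^\kappa}$ and $\alpha$ are laws in $P$.
\item The word $\alpha$ is not a law in $\F_p[P/A]\rtimes P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $T$ and $b$ from Lemma \ref{l:aux}. The group $H=Q\times T$ satisfies $\lambda$. Consider the $H$-module
\[
M=M_0\oplus\dots\oplus M_n,\qquad M_0=\F_p[H]^l,\qquad M_i=\F_p[H]\quad(i\ge1).
\]
In the tensor algebra of $M$, modulo all terms of degree greater than $\kappa$, let $\mathfrak m$ be the ideal generated by $M$. Put
\[
N=1+\mathfrak m,\qquad A=1+M^{\otimes\kappa},\qquad P=N\rtimes H.
\]
The group $N$ is nilpotent of class at most $\kappa$, its exponent divides $p^\kappa$, and $A$ is central in it. Every value of $\lambda$ in $P$ lies in $N$. This gives (1) and (4).

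Let $\hat g\in M$ denote the linear part of $g\in N$. The map $g\mapsto\hat g$ extends to an epimorphism $P\to M\rtimes H$ that kills $A$, and
\[
[g_1,\dots,g_\kappa]=1+[\hat g_1,\dots,\hat g_\kappa]\qquad(g_1,\dots,g_\kappa\in N).
\]
For $\mathbf v=(v',v'',v_1,\dots,v_n)\in M^{n+2}$ and $\mathbf h\in H^n$, set
\[
\Lambda(\mathbf v,\mathbf h)=[v',v'',v_1,v_1h_1,\dots,v_n,v_nh_n].
\]
Then
\begin{equation}\label{e:gamma}
\gamma(\mathbf x;\mathbf y')=1+\Lambda(\mathbf v,\mathbf h)\in A,
\end{equation}
where $\mathbf h$ is the image of $\mathbf x$ in $H^n$, and $\mathbf v=\mathbf v(\mathbf y')$ lists the linear parts of the values of $\lambda',\lambda'',\lambda_1,\dots,\lambda_n$.

Call $\mathbf v$ \emph{good} if $v',v''$ are independent vectors of $M_0$, and each $v_i$ is a non-zero vector of $M_i$ supported on a single coset $\{q_i\}\times T$. Define
\begin{align*}
S&=\{1+\Lambda(\mathbf v,\mathbf h)\mid \mathbf v\text{ is good and }\bar{\mathbf h}\in X\},\\
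\mathcal G&=\{\mathbf y'\mid \mathbf v(\mathbf y')\text{ is good}\}.
\end{align*}
Each of the $l+n$ free summands $\F_p[H]$ of $M$ contains a copy of $b\in\F_p[T]$. This copy is a value of $\lambda$ in $M\rtimes H$, and hence is the linear part of a value of $\lambda$ in $P$. So $\mathcal G$ is non-empty.

Lemma \ref{l:lie} shows that $1\notin S$. Rescaling $v'$ shows that $S$ is closed under powers prime to $p$. The subgroup $N$ centralises $S$. An element $h\in H$ preserves goodness and takes $\Lambda(\mathbf v,\mathbf h)$ to $\Lambda(\mathbf vh,\mathbf h^h)$, so it preserves $S$, because $X$ is invariant under conjugation. This proves (2).

Suppose that $1+\Lambda(\mathbf v,\mathbf h)\in S$, say $\Lambda(\mathbf v,\mathbf h)=\Lambda(\mathbf w,\mathbf h')$ with $\mathbf w$ good and $\bar{\mathbf h}'\in X$. By Lemma \ref{l:lie},
\[
\<v',v''\>=\<w',w''\>,\qquad \<v_i\>=\<w_i\>,\qquad \<v_ih_i\>=\<w_ih'_i\>.
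\]
The first two equalities show that $\mathbf v$ is good, and that $v_i$ and $w_i$ are supported on the same coset $\{q_i\}\times T$. Comparing supports in the third gives $q_i\bar h_i=q_i\bar h_i'$. Thus $\bar{\mathbf h}=\bar{\mathbf h}'\in X$. Together with (\ref{e:gamma}), this proves (3).

For (5), note that $\F_p[T]\rtimes T$ is a subgroup of $\F_p[P/A]\rtimes P$, so $\mu_0$ can take the value $b$. Let $\mu_1,\dots,\mu_l$ take values $g_1,\dots,g_l\in N$ whose linear parts are the $l$ copies of $b$ in $M_0$. Then $\alpha$ takes the value
\[
b(g_1-1)\cdots(g_l-1)\in\F_p[P/A].
\]
Project this element to the group ring $\F_p[M\rtimes H]$ and expand it. The $\hat g_j$ are linearly independent and $T\cap M=1$, so the group elements that appear are all distinct. Hence the value is non-zero.
\end{proof}

\section{Reading the record}\label{s:read}

Let $P$, $A$ and $S$ be as in Proposition \ref{p:record}. Consider the permutation modules $V=\F_p[P]$ and $Z=\F_p[P/A]$, with the natural map $\pi:V\to Z$. We write $\xi_q$, for $q\in P$, for the basis of $V$, and regard $\Sym(V)$ as the polynomial ring in these variables. The action is $\xi_qg=\xi_{qg}$.

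Call a monomial of degree $p$ \emph{special} if it has the form
\[
\xi_q\,\xi_{qs}\cdots\xi_{qs^{p-1}}\qquad(q\in P,\ s\in S).
\]
Define a linear map $\theta:\Sym^p(V)\to Z$ by sending this monomial to $qA$, and every monomial that is not special to $0$. This is well defined because all of the subscripts lie in $qA$. It is $P$-equivariant because $S$ is closed under conjugation, and it is surjective because $S$ is non-empty.

\begin{lemma}\label{l:frob}
For all $v\in V$ and $g\in A$,
\[
\theta\big(v\cdot(vg)\cdots(vg^{p-1})\big)=
\begin{cases}\pi(v)&\text{if }g\in S,\\ 0&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
Write $v=\sum_q a_q\xi_q$. The left-hand side is
\[
\sum_{(q_0,\dots,q_{p-1})}a_{q_0}\cdots a_{q_{p-1}}\
\theta\big(\xi_{q_0}\,\xi_{q_1g}\cdots\xi_{q_{p-1}g^{p-1}}\big).
\]
Replacing the tuple by $(q_{p-1},q_0,\dots,q_{p-2})$ preserves the coefficient. Since $g^p=1$, it translates the monomial by $g$. As $g$ acts trivially on $Z$, the summand is unchanged. The non-constant tuples fall into orbits of size $p$, so they contribute nothing. What remains is
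\[
\sum_q a_q^p\ \theta\big(\xi_q\,\xi_{qg}\cdots\xi_{qg^{p-1}}\big).
\]
Here $a_q^p=a_q$. The monomial is special exactly when $\<g\>=\<s\>$ for some $s\in S$, which by Proposition \ref{p:record}(2) means that $g\in S$.
\end{proof}

Define
\[
R=\Sym(V)\Big/\Big(\ker\theta\oplus\bigoplus_{d>p}\Sym^d(V)\Big).
\]
This is a graded commutative algebra on which $P$ acts by automorphisms. We have $R_0=\F_p$ and $R_1=V$, and $\theta$ identifies $R_p$ with $Z$. Let $\mathfrak n$ be the ideal of elements with zero constant term, and let $B=1+\mathfrak n$. This is an abelian group of exponent dividing $p^2$, and taking linear parts defines a $P$-equivariant epimorphism $B\to V$.

\section{The proof of Theorem \ref{t:tech}}\label{s:proof}

Define $\Phi$ by (\ref{e:Phi}), with $\omega$ from Lemma \ref{l:aux} and with $\alpha,\gamma$ from Section \ref{s:record}. This word can be computed from $p$, $\lambda$ and $n$.

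Given $Q$ and $X$, construct $P$, $R$ and $B$ as above. The group $B\rtimes P$ acts on the additive group of $R$, with $B$ acting by multiplication. Put
\[
W=R\otimes\F_p[U],\qquad E=W\rtimes\big((B\rtimes P)\times U\big).
\]
By Proposition \ref{p:record}(1), the kernel of $E\to P\to Q$ is a soluble $p$-group, and it is finite if $Q$ is. We make an arbitrary substitution in $E$ and evaluate the three ingredients of $\Phi$.

\subsection*{The value of $\omega$}
The word $y^f$ is a law in $U$. The word $\lambda^e$ is a law in $B\rtimes P$, by Proposition \ref{p:record}(4) and the choice of $e$. So the values of these two words commute modulo $W$, and the value of $\omega$ is some $w\in W$. Let $w_0\in\F_p[U]$ be its component in degree $0$. Since $E$ contains $(R_0\otimes\F_p[U])\rtimes U$, Lemma \ref{l:aux}(2) shows that $w_0\neq0$ for some choice of the variables of $\omega$.

\subsection*{The value of $\alpha$}
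The word $\alpha$ is a law in $P$, and also in $U$, because $l\ge c$. So its value modulo $W$ is some $\beta\in B$. Let $v\in V$ be the linear part of $\beta$. The group $B\rtimes P$ maps onto $Z\rtimes P$, taking $\beta$ to $\pi(v)$. Hence, by Proposition \ref{p:record}(5), $\pi(v)\neq0$ for some choice of the variables of $\alpha$.

\subsection*{The value of $\gamma$}
Its image in $P$ is some $g\in A$. Since $B$ is abelian and commutes with $U$, the value of $\alpha^{\gamma^j}$ modulo $W$ is $\beta^{g^j}\in B$. This element has linear part $vg^j$.

\subsection*{The end of the proof}
Write $W$ additively. Then $\Phi$ takes the value
\[
w\,(\beta-1)(\beta^{g}-1)\cdots(\beta^{g^{p-1}}-1).
\]
The $p$ bracketed factors lie in $\mathfrak n$, and $\mathfrak n^{p+1}=0$. So only their linear parts and the component $w_0$ contribute, and the value is
\[
\theta\big(v\cdot(vg)\cdots(vg^{p-1})\big)\otimes w_0\ \in\ Z\otimes\F_p[U].
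\]
By Lemma \ref{l:frob}, this is $\pi(v)\otimes w_0$ if $g\in S$, and is zero otherwise. By Proposition \ref{p:record}(3), $g\in S$ exactly when $\bar{\mathbf x}\in X$ and the image of $\mathbf y'$ in $P$ belongs to $\mathcal G$.

Define $\Psi(\mathbf y)$ to be $\pi(v)\otimes w_0$ if the image of $\mathbf y'$ belongs to $\mathcal G$, and to be trivial otherwise. This does not depend on $\mathbf x$, and it satisfies the required formula. The three conditions $w_0\ne0$, $\pi(v)\ne0$ and $\mathbf y'\in\mathcal G$ concern disjoint sets of variables, so they can be met simultaneously. Hence $\Psi$ is not identically trivial.\qed

\section{Undecidable properties of laws}\label{s:laws}

Apply Theorem \ref{t:tech} with $n=6$ and with $\lambda$ the commutator of two variables, so that $Q$ may be any abelian group. To an affine expression $az_j+b$ with integer coefficients we associate the group word $z_j^ax^b$. If $\eta$ is a $5$-tuple of such expressions, with associated words $\eta_1,\dots,\eta_5$, we write
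\[
\Phi\<\eta\>=\Phi(x,\eta_1,\dots,\eta_5;\mathbf y).
\]
Let $i_+$ be the accepting state of the machine in Section \ref{s:machine}. Let $u$ be the law equivalent to the following finite list:
\begin{align}
\Phi\<\sigma_\nu(\mathbf z)\>&=\Phi\<\tau_\nu(\mathbf z)\>&&\text{for each move }\nu,\label{e:move}\\
\Phi\<i_+,z_1,z_2,z_3,z_4\>&=1,\label{e:accept}\\
\Phi\<i,z_1,z_2,z_3,0\>&=1&&\text{for }1\le i\le s.\label{e:clock}
\end{align}
Finally, put $v_k=\Phi\<\mathbf c_k\>$. This is a word in $x$ and $\mathbf y$.

\begin{theorem}\label{t:tri}
\begin{enumerate}
\item If $k$ is accepted, then every group satisfying $u$ satisfies $v_k$.
\item If the run on $k$ is infinite, then every periodic group satisfying $u$ satisfies $v_k$, but some soluble group satisfies $u$ and not $v_k$.
\item If $k$ is rejected, then some finite $p$-group satisfies $u$ and not $v_k$.
\end{enumerate}
\end{theorem}

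\begin{proof}
Fix values of $x$ and $\mathbf y$ in a group satisfying $u$. Substituting powers of $x$ for the $z_j$ in (\ref{e:move}) shows that $\Phi\<\mathbf c\>$ has the same value for all points $\mathbf c$ in the run on $k$. If the run reaches the accepting state, this value is $1$, by (\ref{e:accept}). If the run is infinite and $x$ has finite order, then the clock eventually equals that order, and the value is $1$, by (\ref{e:clock}).

It remains to construct the examples. Proposition \ref{p:machine} provides an admissible set $Y\subseteq Q^5$ containing $\mathbf c_k$, where $Q=\Z$ in case (2) and $Q$ is a finite cyclic $p$-group in case (3). Write $Q$ additively, with generator $1$, and let $E$ be the group given by Theorem \ref{t:tech} for
\[
X=\{1\}\times Y\subseteq Q^6.
\]
It is soluble, and in case (3) it is a finite $p$-group. For any substitution in $E$, the word $\Phi\<\eta\>$ takes the value $\Psi(\mathbf y)$ if $\bar x$ is the generator $1$ and $\eta(\bar{\mathbf z})\in Y$. Otherwise its value is trivial. Admissibility therefore implies that (\ref{e:move}), (\ref{e:accept}) and (\ref{e:clock}) hold in $E$. Since $\mathbf c_k\in Y$ and $\Psi$ is not identically trivial, $v_k$ fails in $E$.
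\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:tri}, some finite group satisfies $u$ but not $v_k$ if and only if $k$ is rejected. The set of such $k$ is recursively enumerable and not recursive.

The two refinements stated in the introduction follow as well. Suppose that a class $\mathcal C$ contains all finite $p$-groups. Then the set of $k$ for which $u$ implies $v_k$ in $\mathcal C$ contains every accepted input and no rejected input. By (M1) it is not recursive. By (M2), the problem for finite groups is already undecidable for odd $k$, and for these $k$ the word $v_k$ is never a consequence of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fixed}]
Let $v=\Phi\<0,0,0,0,0\>$, and let $u_k$ be the conjunction of $u$ with the law $v=v_k$. If $k$ is not rejected, then every finite group satisfying $u_k$ satisfies $v$, by Theorem \ref{t:tri}.

If $k$ is rejected, repeat the construction above with $Y\cup\{(0,0,0,0,0)\}$ in place of $Y$. The first coordinate of the new point is not a state, so the resulting finite $p$-group still satisfies $u$. The words $v$ and $v_k$ define the same non-trivial word map on it. So it satisfies $u_k$ and not $v$.

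Thus $u_k$ implies $v$ in finite groups, or in finite $p$-groups, exactly when $k$ is not rejected. For the statement about equivalence, compare $u_k$ with the conjunction $u_k'$ of $u_k$ and $v$.
\end{proof}

These results can be phrased in terms of profinite completions. Let $d$ be the number of variables $x,\mathbf y$, and let $F_d(u)$ be the relatively free group of rank $d$ in the variety defined by $u$.

\begin{corollary}
No algorithm can decide which words are trivial in the profinite completion of $F_d(u)$. Nor can an algorithm decide, given laws $u'$ and $u''$, whether $F_d(u')$ and $F_d(u'')$ have isomorphic profinite completions. Both statements also hold for pro-$p$ completions.
\end{corollary}

\begin{proof}
A word in $d$ variables is trivial in the completion of $F_d(u)$ exactly when it is a law in every finite group (respectively, finite $p$-group) satisfying $u$. This gives the first statement. Finitely generated profinite groups are Hopfian. So the completions of $F_d(u_k)$ and $F_d(u_k')$ are isomorphic exactly when the natural epimorphism between them is injective. This happens exactly when $k$ is not rejected.
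\end{proof}

\section{From relations to laws}\label{s:rel}

\begin{proof}[Proof of Theorem \ref{t:rel}]
Let $G=\<a_1,\dots,a_n\mid r_1,\dots,r_h\>$, and let $\Phi(\mathbf x,t;\mathbf y)$ be the word given by Theorem \ref{t:tech} for $\lambda$ and $n+1$. Let $u$ be the conjunction of the laws
\begin{align*}
\Phi(\mathbf x,\ t\,r_i(\mathbf x)^{z};\ \mathbf y)&=\Phi(\mathbf x,t;\mathbf y)\qquad(1\le i\le h),\\
\Phi(\mathbf x,\ t\,\lambda(\mathbf z);\ \mathbf y)&=\Phi(\mathbf x,t;\mathbf y),
\end{align*}
where $z$ and $\mathbf z$ are new variables. Let $v_w$ be the law
\[
\Phi(\mathbf x,w(\mathbf x);\mathbf y)=\Phi(\mathbf x,1;\mathbf y).
\]

Assume (1), and fix $\mathbf x$ and $\mathbf y$ in a group $E\in\mathcal C$ that satisfies $u$. The elements $g$ such that $\Phi(\mathbf x,tg;\mathbf y)=\Phi(\mathbf x,t;\mathbf y)$ for all $t\in E$ form a subgroup. By $u$, this subgroup contains the normal subgroup $K$ generated by the $r_i(\mathbf x)$ and the values of $\lambda$. The quotient $E/K$ belongs to $\mathcal C$ and satisfies $\lambda$, and $a_i\mapsto x_iK$ defines a homomorphism $G\to E/K$. Hence $w(\mathbf x)\in K$, and $v_w$ holds.

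Conversely, suppose that $Q\in\mathcal C$ satisfies $\lambda$ and that $\phi:G\to Q$ has $\phi(w)\neq1$. Let $X\subseteq Q^{n+1}$ be the set of simultaneous conjugates of $(\phi(\mathbf a),1)$. The corresponding group $E$ belongs to $\mathcal C$. If $\bar{\mathbf x}$ is not conjugate to $\phi(\mathbf a)$, then both sides of each law in $u$ are trivial. If it is, then $r_i(\mathbf x)^z$ and $\lambda(\mathbf z)$ have trivial image in $Q$, so the two sides again agree. Thus $E$ satisfies $u$. But if $\bar{\mathbf x}=\phi(\mathbf a)$ and $\Psi(\mathbf y)\ne1$, then the two sides of $v_w$ are $1$ and $\Psi(\mathbf y)$.
\end{proof}

The word $v$ in Theorem \ref{t:fixed} was designed for the purpose, and our method does not allow us to replace it by a familiar law.

\begin{question}
Is there an integer $d$ for which it is undecidable whether a given law forces finite groups to be soluble of derived length at most $d$?
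\end{question}

\end{document}
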